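\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title{Words of few syllables in the lower central series}
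\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of syllables of a non-trivial element in the
$k$-th term of the lower central series of a free group grows faster than
any linear function of $k$, however large the exponents are. This answers
a question of Keren. More generally, for words with exponents in a field
$K$ of characteristic zero, the growth is superlinear if and only if $K$
contains only finitely many of the numbers $2\cos(2\pi/N)$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_r$, and
$F=\gamma_1(F)\supset\gamma_2(F)\supset\cdots$ its lower central series.
An element $w\neq1$ can be written uniquely as
\[
w=x_{i_1}^{e_1}x_{i_2}^{e_2}\cdots x_{i_T}^{e_T}
\qquad(e_j\neq0,\ i_j\neq i_{j+1}).
\]
The $T$ factors are its \emph{syllables}. We ask how small $T$ can be if
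$w\in\gamma_k(F)$. In geometric terms, we ask how many segments a reduced
axis-parallel lattice path needs if all its iterated integrals of order
$1,\ldots,k-1$ vanish (cf.\ \cite{HL}).

The free calculus of Fox \cite{Fox} shows that such a word has at least
$k/2$ letters. Malestein and Putman \cite{MP} proved $T\geq k$. Keren
\cite{Ke} recently obtained $T\geq2k$, found that equality occurs for
$k=2,3,4$, and left open whether the constant $2$ can be improved for
large $k$. In the other direction, Elkasapy \cite{El}, following
Elkasapy and Thom \cite{ET}, constructed elements of $\gamma_k(F)$ with
$O(k^{1.4405})$ letters. These words are used in Kuperberg's form of the
Solovay--Kitaev algorithm \cite{Ku}. We show that the constant $2$ can be
replaced by any constant.

\begin{MainTheorem}[cf.\ Corollary~\ref{cor:free}]
\label{thm:A}
For every $C>0$ there is $k_0$ such that, for $k\geq k_0$ and every free
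group $F$, each non-trivial element of $\gamma_k(F)$ has at least $Ck$
syllables.
\end{MainTheorem}

The same bound of course holds for the number of letters. The statement
about syllables is of a different nature, because the exponents are free
parameters and the answer depends on their arithmetic. To see this, let
$K$ be a field of characteristic zero, and let $F_K$ be the free product of
two copies $\{a^t\}_{t\in K}$ and $\{b^t\}_{t\in K}$ of its additive group.
We write $|w|$ for the number of syllables of $w\in F_K$. The rule
$a^t\mapsto e^{tA}$, $b^t\mapsto e^{tB}$ turns $w$ into a power series in
two non-commuting variables. The \emph{depth} $\dep(w)$ is the order of
vanishing of $w-1$. For integer exponents, a theorem of Magnus \cite{Ma}
says that $\dep(w)\geq k$ if and only if $w$ lies in $\gamma_k$. We put
\[
\delta_K(T)=\max\{\dep(w)\mid w\in F_K,\ 1\leq|w|\leq T\}.
\]
Let us call $K$ \emph{cyclotomically finite} if $\zeta+\zeta^{-1}\in K$ for
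only finitely many roots of unity $\zeta$. Finitely generated fields over
$\QQ$ and $p$-adic fields have this property, and $\RR$ does not.

\begin{MainTheorem}[cf.\ Proposition~\ref{prop:dihedral} and
Theorem~\ref{thm:main}]
\label{thm:B}
If $K$ is cyclotomically finite, then $\delta_K(T)/T\to0$ as $T\to\infty$.
Otherwise $\delta_K(2N)\geq N$ for infinitely many $N$.
\end{MainTheorem}

Thus no argument that is valid for real exponents can improve Keren's
constant. The linear examples over $\RR$ are in substance known: they are a
form of Uhrig's pulse sequences \cite{Uh}, whose order was established by
Yang and Liu \cite{YL}. Our contribution is the converse, that linear
examples require roots of unity.

The proof has two halves. The corners of a word of depth $k$, taken with
alternating signs, annihilate all polynomial functions of degree less than
$k$; this is a version of Fox's calculus. In \S\ref{sec:extremal} we assume
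that $\limsup\delta_K(T)/T>0$ and take nearly extremal words. We bound the
degree needed to tell apart corners which agree in a fixed nilpotent
quotient, and find that it is less than $k$ by a fixed proportion. Part of
the saving comes from Newton's identities, as in the
Prouhet--Tarry--Escott problem. What remains is a relation of large order
in the fixed quotient. In \S\ref{sec:curves}, an argument of
Cayley--Bacharach type (cf.\ \cite{EGH}) puts its support on an algebraic
curve. Passing from one corner to the next then defines automorphisms of
this curve. Summation by parts forces their orbits to close up, and this
needs roots of unity.

\section{Polynomial functions on free nilpotent groups}

Throughout, $K$ is a field of characteristic zero. For a power series $g$
in $A$ and $B$, we denote by $c_I(g)$ the coefficient of a monomial $I$,
and by $\ord(g)$ the least degree of a non-zero term. Depth is invariant
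under conjugation and inversion, and
\[
\dep(g^{-1}h)=\ord(g-h),\qquad \dep(gh)\geq\min\{\dep(g),\dep(h)\}.
\]
Let us first recall the linear bound.

\begin{Lemma}[cf.\ \cite{MP}]
\label{lem:linear}
If $1\neq w\in F_K$, then $\dep(w)\leq|w|$.
\end{Lemma}

\begin{proof}
Let $I$ be the alternating monomial of degree $|w|$ which follows the
syllables of $w$. Each syllable must supply exactly one letter of $I$, so
$c_I(w)$ is the product of the exponents.
\end{proof}

For $s\geq1$, let $N_s$ be the algebraic group of exponentials of Lie
series in $A$ and $B$, taken modulo terms of degree greater than $s$. All
the natural maps to $N_s$ are denoted by $\pi_s$. Let $R_D$ be the linear
span of the functions $c_{I_1}\cdots c_{I_m}$ with
$\sum_j\deg I_j\leq D$. On $N_s$ we also require $\deg I_j\leq s$. We call
these the functions of \emph{degree} at most $D$. By the shuffle relations
\cite[Chapter~3]{Re}, $R_D$ is already spanned by the $c_I$ with
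$\deg I\leq D$. This holds on $F_K$, and on $N_s$ if $D\leq s$.

A coset $\{ga^t\}$ is an \emph{$a$-line}, and a coset $\{gb^t\}$ is a
\emph{$b$-line}. The function $x=c_A$ is an affine coordinate on every
$a$-line, and $y=c_B$ is one on every $b$-line. For $D\leq s$, let $R_D^a$
be spanned by $1$ and those $c_I$ of degree at most $D$ for which $I$ ends
in $B$. These functions are constant on $a$-lines. Defining $R_D^b$
symmetrically, we have
\begin{equation}
\label{eq:sum}
R_D=R_D^a+R_D^b\qquad(D\leq s).
\end{equation}

Let $C$ be a finite subset of $F_K$ or of $N_s(K)$ with $|C|\geq2$. We
denote by $d(C)$ the minimum of $\ord(g-h)$ over distinct $g,h\in C$. The
classes of the equivalence relation $\ord(g-h)>d(C)$ are the
\emph{children} of $C$. Their number is denoted by $m(C)$; it is at least
$2$.

\begin{Lemma}
\label{lem:split}
There is $P\in R_{d(C)}$ which is constant on each child of $C$ and takes
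distinct values on distinct children. Consequently, the indicator function
of a child is the restriction to $C$ of a function of degree at most
$(m(C)-1)d(C)$.
\end{Lemma}

\begin{proof}
Take a general linear combination of the $c_I$ with $\deg I=d(C)$, and
apply Lagrange interpolation.
\end{proof}

\section{Words attached to dihedral groups}

Here we prove the easy half of Theorem~\ref{thm:B}.

\begin{Proposition}
\label{prop:dihedral}
Let $\zeta$ be a primitive $N$-th root of unity with $N\geq3$. If
$\zeta+\zeta^{-1}\in K$, then there is $w\in F_K$ with $|w|=2N$ and
$\dep(w)\geq N$.
\end{Proposition}

\begin{proof}
Consider the reflections
\[
\sigma(X,Y)=(-X,\,Y+X),\qquad
\tau(X,Y)=\bigl(X+(2+\zeta+\zeta^{-1})Y,\,-Y\bigr)
\]
of $K^2$. Their product has eigenvalues $\zeta^{\pm1}$, so they generate a
dihedral group with $N$ distinct mirrors. For $v\in K^2$, define
$(v_j)_{j\in\ZZ/2N}$ by $v_0=v$, $v_{2i+1}=\sigma v_{2i}$ and
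$v_{2i+2}=\tau v_{2i+1}$. We set
\[
W(v)=\prod_{i=0}^{N-1}a^{X(v_{2i})}\,b^{Y(v_{2i+1})}.
\]
The word $W(\tau\sigma v)$ is a cyclic permutation of $W(v)$. Moreover,
\[
W(\sigma v)=\prod_{i=0}^{N-1}a^{-X(v_{-2i})}\,b^{-Y(v_{-2i-1})}
\]
is a cyclic permutation of $W(v)^{-1}$.

Regard $v$ as a variable. Let $L(v)$ be the lowest non-zero homogeneous
part of $W(v)-1$, and $d$ its degree. The coefficients of $L$ are forms of
degree $d$ in $v$. The two symmetries give $L\circ\tau\sigma=L$ and
$L\circ\sigma=-L$. Hence $L$ vanishes on all the mirrors, so $d\geq N$. It
remains to choose $v\in K^2$ so that no exponent vanishes.
\end{proof}

\begin{Remark}
For $N=6$ and $v=(1,1)$ we obtain
\[
a\,b^2a^5b^3a^4b\,a^{-1}b^{-2}a^{-5}b^{-3}a^{-4}b^{-1}\in\gamma_6 .
\]
So Keren's bound is attained for $k=6$ as well.
\end{Remark}

\section{Cycles}

\begin{Definition}
A \emph{cycle} in $N_s(K)$ is a non-zero finitely supported function
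$\mu:N_s(K)\to K$ whose sum over every $a$-line and over every $b$-line is
zero. Its \emph{order} $\ord(\mu)$ is the least degree of a function $P$
with $\sum_\xi\mu(\xi)P(\xi)\neq0$.
\end{Definition}

A line which meets the support of a cycle meets it at least twice. Also, a
function which is non-zero at exactly one point of the support has degree
at least $\ord(\mu)$. The point of the next bound is that it does not
depend on $s$.

\begin{Lemma}
\label{lem:support}
A cycle $\mu$ with support $S$ satisfies $\ord(\mu)\leq2|S|$.
\end{Lemma}

\begin{proof}
Let $C\subset S$ have at least two points, and put $d=d(C)\leq s$. From
each point of $C$, walk $\lceil d/2\rceil-1$ non-zero steps inside $S$,
along $a$-lines and $b$-lines alternately. By Lemma~\ref{lem:linear}, each
walk visits $\lceil d/2\rceil$ distinct points. If the walks from
$\xi\neq\xi'$ met, then $\xi^{-1}\xi'$ would be the image of a non-trivial
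word with fewer than $d$ syllables. Lemma~\ref{lem:linear} would give
$\ord(\xi-\xi')<d$, which is false. Therefore $d(C)\leq2|S|/|C|$.

Now let $C_0=S$, and let $C_{i+1}$ be a smallest child of $C_i$, until one
point is left. We have $|C_{i+1}|\leq|C_i|/m(C_i)$. By
Lemma~\ref{lem:split}, the indicator function of the last point is the
restriction to $S$ of a function of degree at most
\[
\sum_i(m(C_i)-1)d(C_i)
\leq2|S|\sum_i\Bigl(\frac1{|C_{i+1}|}-\frac1{|C_i|}\Bigr)\leq2|S|.
\qedhere
\]
\end{proof}

\section{Cycles attached to extremal words}
\label{sec:extremal}

In this section we assume that
\[
\kappa=\limsup_{T\to\infty}\delta_K(T)/T>0 .
\]
We put $\lambda=1.001\kappa$ and fix $s_1\geq1$ such that
$\delta_K(n)\leq\lambda n$ for $n\geq s_1$. We consider a sequence of words
$w$ for which $T=|w|$ tends to infinity and $k=\dep(w)$ satisfies
$k/T\to\kappa$. After a conjugation, which does not increase the number of
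syllables, we may assume that $w$ begins with a power of $a$ and ends with
a power of $b$. Thus $T$ is even. We always take $T$ to be large.

Let $g_j$ be the product of the first $j$ syllables of $w$, and extend this
notation to $j\in\ZZ$ by $g_{j+T}=wg_j$. The elements $g_0,\ldots,g_{T-1}$
are the \emph{corners} of $w$. For a set $C$ of corners, we set
\[
f_C=\sum_{g_j\in C}(-1)^jg_j,\qquad o(C)=\ord(f_C).
\]
Equivalently, $o(C)$ is the least degree of a function $P$ with
$\sum_{g_j\in C}(-1)^jP(g_j)\neq0$. All monomials of $g_{j+1}-g_j$ end in
$A$ if $j$ is even, and in $B$ if $j$ is odd. So the part of $w-1$ ending
in $A$ is $-\sum_{j<T}(-1)^jg_j$. Hence
\begin{equation}
\label{eq:corners}
\sum_{j=0}^{T-1}(-1)^jP(g_j)=0\qquad\text{for all }P\in R_{k-1}.
\end{equation}

For $i\not\equiv j\pmod T$, put $d(i,j)=\ord(g_i-g_j)$, and let $\|i-j\|$
be the distance in $\ZZ/T$. If $|i-j|\leq T/2$, then
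$d(i,j)\leq\delta_K(|i-j|)<k$. Since $\ord(g_{j+T}-g_j)=k$, the number
$d(i,j)$ depends only on $i$ and $j$ modulo $T$. Using
Lemma~\ref{lem:linear}, we get
\begin{equation}
\label{eq:distance}
d(i,j)\geq s_1\quad\Longrightarrow\quad d(i,j)\leq\lambda\|i-j\|.
\end{equation}
An \emph{$s$-class} is a non-empty fiber of $\pi_s$ on the set of corners.

\begin{Proposition}
\label{prop:saving}
For every $s\geq s_1$, some $s$-class $C$ has $o(C)\leq0.99\lambda T$.
\end{Proposition}

\begin{proof}
Call a set of corners \emph{balanced} if it has as many even indices as odd
ones, that is, if $o(C)>0$. We may assume that all the $s$-classes are
balanced. We build a forest with the $s$-classes as its roots. If all the
children of a node are balanced, we attach them to it and call the node
\emph{inner}. Otherwise the node is a \emph{leaf}. Every node is balanced,
and the leaves partition the corners. A node $C$ contains two corners at
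distance at most $T/|C|$. Thus \eqref{eq:distance} gives
\begin{equation}
\label{eq:node}
d(C)\leq\lambda T/|C|.
\end{equation}

If $C'$ is a child of $C$, then Lemma~\ref{lem:split} shows that
\[
o(C)\leq(m(C)-1)d(C)+o(C').
\]
For a leaf $C$, take $P$ as in Lemma~\ref{lem:split}. The values of $P$ at
the even and at the odd corners of $C$ form two multisets of size $|C|/2$.
They are different because some child is not balanced. By Newton's
identities, one of their first $|C|/2$ power sums differs. Hence
\[
o(C)\leq|C|\,d(C)/2 .
\]

Let $o$ be the minimum of $o(C)$ over the $s$-classes. We apply these
inequalities along the branch which contains a given corner, and average
over the $T$ corners. The sum of $m(C)-1$ over the inner nodes is at most
the number of leaves. So, by \eqref{eq:node},
\begin{align*}
o&\leq\frac1T\sum_{C\text{ inner}}|C|(m(C)-1)d(C)
 +\frac1T\sum_{C\text{ leaf}}\frac{|C|^2d(C)}2\\
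&\leq\sum_{C\text{ leaf}}\Bigl(\lambda+\frac{|C|^2d(C)}{2T}\Bigr).
\end{align*}
The term of a leaf $C$ is at most $\lambda(1+|C|/2)\leq\lambda|C|$. Call
the leaf \emph{bad} if $|C|=2$ and $d(C)>0.48\lambda T$. If it is not bad,
then its term is at most $0.98\lambda|C|$. It is therefore enough to prove
the following.

\begin{Claim}
At most $T/2$ corners lie in bad leaves.
\end{Claim}

Suppose that the indices $i$ and $i'$ belong to bad leaves, and that
$0.04T\leq i'-i\leq0.1T$. By \eqref{eq:distance}, their partners are
represented by integers $j$ and $j'$ with
\[
|j-i-T/2|<0.02T,\qquad|j'-i'-T/2|<0.02T .
\]
Thus $0<j'-j<0.14T$. The indices $i$ and $j$ have opposite parity, so the
words $p=g_i^{-1}g_{i'}$ and $q=g_j^{-1}g_{j'}$ begin with different
generators. Hence $p^{-1}q$ is non-trivial. It has at most $0.24T$
syllables, so its depth is at most $0.24\lambda T$. On the other hand,
\[
q=(g_i^{-1}g_j)^{-1}\,p\,(g_{i'}^{-1}g_{j'})
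\]
shows that $\dep(p^{-1}q)>0.48\lambda T$, a contradiction. So an arc of
length $0.1T$ contains at most $0.04T+1$ indices of bad leaves. The total
is at most $0.4T+10\leq T/2$.
\end{proof}

\begin{Proposition}
\label{prop:cycle}
Fix $s\geq s_1$. If $T$ is large, then there is a cycle $\mu$ in $N_s(K)$
which is supported on the images of the corners and has
$\ord(\mu)\geq\kappa T/200$.
\end{Proposition}

\begin{proof}
Let $o$ be as in the previous proof. Then
$k-o\geq k-0.99\lambda T\geq\kappa T/200$. Choose a monomial $I$ of degree
$o$ which occurs in $f_C$ for some $s$-class $C$. For $\xi\in N_s(K)$, let
$C(\xi)$ be the set of corners over $\xi$, and put
\[
\mu(\xi)=c_I(f_{C(\xi)}).
\]
Then $\mu\neq0$. If $P$ is a function on $N_s$ of degree less than $k-o$,
then \eqref{eq:corners}, applied to $c_I\cdot(P\circ\pi_s)$, gives
$\sum_\xi\mu(\xi)P(\xi)=0$.

Let $\ell$ be an $a$-line of $N_s(K)$. The corners over $\ell$ fall into
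pairs $\{g_{2i},g_{2i+1}\}$, and $g_je^{-x(g_j)A}$ is the same for both
members of a pair. Therefore
\[
\sum_{\xi\in\ell}f_{C(\xi)}\,e^{-x(\xi)A}=0 .
\]
Every $f_{C(\xi)}$ has order at least $o$, so the coefficient of $I$ on the
left is $\sum_{\xi\in\ell}\mu(\xi)$. For a $b$-line we use the pairs
$\{g_{2i-1},g_{2i}\}$ and $\{g_{T-1},g_0\}$. As $\ord(g_T-g_0)=k>s$, the
corresponding identity holds modulo terms of degree at least $k$. This
suffices because $k>o$.
\end{proof}

\section{Cycles of large order}
\label{sec:curves}

This section contains the geometric and arithmetic part of the proof.

\begin{Theorem}
\label{thm:cycles}
Let $K$ be cyclotomically finite, and let $\epsilon>0$ and $s_0\geq1$. If
$s$ is sufficiently large, then $|\pi_{s_0}(\Supp\mu)|$ is bounded as $\mu$
runs over the cycles in $N_s(K)$ with $\ord(\mu)\geq\epsilon|\Supp\mu|$.
\end{Theorem}

\begin{proof}
An element of order $N$ in $\PGL_2(K)$ satisfies
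$\operatorname{tr}^2/\det=2+\zeta+\zeta^{-1}$ for a primitive $N$-th root
of unity $\zeta$. So the finite orders in $\PGL_2(K)$ are bounded, say by
$N_K$. In what follows, $s$ is fixed and large in terms of $\epsilon$,
$s_0$ and $N_K$.

Assume that there are cycles $\mu_n$ as in the statement, with supports
$S_n$, such that $|\pi_{s_0}(S_n)|\to\infty$. We fix a non-principal
ultrafilter, to which ``almost all $n$'' refers. Let $\KK\subset\Omega$ be
the ultrapowers of $K$ and of its algebraic closure. Let
$S\subset N_s(\KK)$ and $\mu:N_s(\Omega)\to\KK$ be the ultraproducts of the
$S_n$ and of the $\mu_n$, extended by zero. Sums weighted by $\mu$ mean
ultraproducts of the corresponding finite sums. Since
$\ord(\mu_n)\to\infty$, we have
\begin{equation}
\label{eq:all}
\sum_\xi\mu(\xi)P(\xi)=0\qquad\text{for all }P\in\Omega[N_s].
\end{equation}

Let $Z$ be the Zariski closure of $S$ over $\Omega$. Each irreducible
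component contains a dense set of $\KK$-points, so it is defined over
$\KK$. We denote by $V_D$ the space of restrictions to $Z$ of the functions
of degree at most $D$ with coefficients in $\Omega$. We put
$h(D)=\dim V_D$ and $C_0=4/\epsilon$.

\begin{Claim}
\label{cl:hilbert}
$h(D)\leq C_0D$ for all $D\geq s$.
\end{Claim}

We view the points of $S_n$ as linear forms on $R_D$. It suffices to bound
their rank for large $n$. Put $i=\lfloor\epsilon|S_n|/3D\rfloor$. For
$j=1,\ldots,i$, let $B_j$ be a maximal independent subset of
$S_n\setminus(B_1\cup\cdots\cup B_{j-1})$. The sizes of these sets do not
increase, so $|B_i|\leq|S_n|/i\leq C_0D$.

Suppose that some $\xi\in S_n$ is not in the span of $B_i$. Then a function
of degree at most $D$ vanishes on
$S_n\setminus(B_1\cup\cdots\cup B_{i-1})$ but not at $\xi$. Let $j<i$. By
removing at most one point $\eta$ from the independent set
$B_j\setminus\{\xi\}$, we get a set whose span does not contain $\xi$. The
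point $\eta$ is separated from $\xi$ by a coordinate, of degree at most
$s\leq D$. So a function of degree at most $2D$ vanishes on
$B_j\setminus\{\xi\}$ but not at $\xi$. The product of these $i$ functions
has degree at most $2iD<\ord(\mu_n)$, and it is non-zero at exactly one
point of $S_n$. This is impossible, and the claim follows.

\medskip
In particular $\dim Z\leq1$. Let $\widetilde Z$ be the disjoint union of
the smooth projective models $\widetilde Y$ of the one-dimensional
components $Y$ of $Z$.

\begin{Claim}
\label{cl:degree}
For $D\geq1$, an element $g$ of $V_D$ has at most $C_0D$ poles on
$\widetilde Z$, counted with multiplicity.
\end{Claim}

The number $m$ of poles is the dimension of $\prod_Y\Omega(Y)$ over
$\Omega(g)$, where $Y$ runs over the components on which $g$ is not
constant. Choose a basis $e_1,\ldots,e_m$ consisting of polynomial
functions. The functions $g^je_l$ with $0\leq j<J$ are linearly independent
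and have degree at most $JD+O(1)$. We apply Claim~\ref{cl:hilbert} and let
$J\to\infty$.

\medskip
Since $h(s)\leq C_0s$, we can fix an integer $D$ with $s/2\leq D\leq s-2$
and $h(D+2)-h(D)\leq5C_0$. We write $V=V_D$ and $C_1=10C_0$. Let
$V^a,V^b\subset V$ be the subspaces coming from $R_D^a$ and $R_D^b$. The
next three claims also hold with $(a,x)$ replaced by $(b,y)$.

\begin{Claim}
\label{cl:codim}
The subspace $V^a+xV^a$ has codimension at most $C_1$ in $V_{D+2}$.
\end{Claim}

An $a$-line which meets $S$ meets it in two points with different values of
$x$. So $P+xQ=0$ with $P,Q\in V^a$ implies $P=Q=0$. Hence
$\dim(V^a+xV^a)=2\dim V^a$, and in the same way $2\dim V^b\leq h(D+1)$. By
\eqref{eq:sum}, we obtain
\[
2\dim V^a\geq2h(D)-h(D+1)\geq h(D+2)-C_1,
\]
which proves the claim.

\medskip
Let $\widetilde Z^a$ be the union of those $\widetilde Y$ for which
$\dim(V^a|_Y)>C_1$.

\begin{Claim}
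\label{cl:involution}
There is an involution $\sigma_a$ of $\widetilde Z^a$, defined over $\KK$,
with the following property. For all but finitely many points $\xi$ of
$\widetilde Z^a$, the $a$-line through $\xi$ meets $Z$ in exactly two
points, namely $\xi$ and $\sigma_a\xi$. In particular $\sigma_a$ fixes the
elements of $V^a$, and $\mu(\sigma_a\xi)=-\mu(\xi)$ for all but finitely
many $\xi$.
\end{Claim}

Let $\dim(V^a|_Y)>C_1$. By Claim~\ref{cl:codim}, the functions $P\in V^a$
with $x^2P\in V^a+xV^a$ form a subspace of codimension at most $C_1$. So we
have a relation
\[
Px^2+Qx+Q'=0\quad\text{on }Z,
\]
where $P,Q,Q'$ are constant on $a$-lines and $P|_Y\neq0$. We may take them
over $\KK$. The map
\[
\xi\longmapsto\xi a^{t(\xi)},\qquad t=-Q/P-2x,
\]
is an involution of the open set $\{P\neq0\}$ of $N_s$. If $\xi\in Z$ lies
in this open set, then the only possible points of $Z$ on its $a$-line are
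$\xi$ and $\xi a^{t(\xi)}$. If moreover $\xi\in S$, then there must be a
second point, so $t(\xi)\neq0$ and $\xi a^{t(\xi)}\in Z$. Since $S\cap Y$
is dense in $Y$, we see that $t|_Y\neq0$ and that the involution maps $Y$
birationally onto a component $Y'$ of $Z$. Clearly
$\dim(V^a|_{Y'})=\dim(V^a|_Y)$. The map sends a general point to the other
point of $Z$ on its line, so it does not depend on the choices. These maps
together give $\sigma_a$.

\medskip
Next we follow the poles. For $\nu\in\widetilde Z$, a real number $t$ and a
finite-dimensional space $W$ of regular functions on $Z$, let $r(W,\nu,t)$
be the codimension in $W$ of the functions $g$ with $\ord_\nu(g)\geq-t$.

\begin{Claim}
\label{cl:poles}
If $r(V,\nu,t)>3C_1$, then $\nu\in\widetilde Z^a$ and
\[
r(V,\sigma_a\nu,t-C_0)\geq r(V,\nu,t)/3 .
\]
\end{Claim}

By Claim~\ref{cl:degree} we have $\ord_\nu(x)\geq-C_0$. So
Claim~\ref{cl:codim} gives
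\[
r(V,\nu,t)\leq C_1+2r(V^a,\nu,t-C_0).
\]
Hence $r(V^a,\nu,t-C_0)\geq r(V,\nu,t)/3>C_1$, and in particular
$\nu\in\widetilde Z^a$. As $\sigma_a$ fixes the elements of $V^a$, the
number $r(V^a,\nu,t-C_0)$ does not change when $\nu$ is replaced by
$\sigma_a\nu$. This proves the claim.

\medskip
The set $\pi_{s_0}(S)$ is infinite. So some coordinate $f=c_I$ with
$\deg I\leq s_0$ is non-constant on some component $Y$. We fix a pole
$\nu_0\in\widetilde Y$ of $f$, and put $L=\lceil8C_0s_0\rceil$.

\begin{Claim}
\label{cl:return}
For some $l$ with $1\leq l\leq L$, the composition
$\psi=(\sigma_b\sigma_a)^l$ is defined on $\widetilde Y$, and is an
automorphism of $\widetilde Y$ which fixes $\nu_0$.
\end{Claim}

Let $J=\lfloor D/s_0\rfloor$. Since $s$ is large, we may assume that
\[
J\geq D/2s_0,\qquad 3^{-2L}J/2>3C_1,\qquad 2LC_0\leq J/4 .
\]
The powers $f^j$ with $J/2<j\leq J$ show that $r(V,\nu_0,J/2)\geq J/2$. By
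Claim~\ref{cl:poles}, the points
$\nu_1=\sigma_a\nu_0$, $\nu_2=\sigma_b\nu_1,\ldots,\nu_{2L}$ are defined,
and
\[
r(V,\nu_j,J/2-jC_0)\geq3^{-j}J/2 .
\]
Thus a general element of $V$ has a pole of order greater than $J/4$ at
every $\nu_j$. By Claim~\ref{cl:degree}, there are at most
$4C_0D/J\leq L$ distinct points among them. So two of
$\nu_0,\nu_2,\ldots,\nu_{2L}$ coincide. Since $\sigma_a$ and $\sigma_b$ are
injective, $\nu_{2l}=\nu_0$ for some $l$ with $1\leq l\leq L$.

\begin{Claim}
\label{cl:infinite}
The automorphism $\psi$ has infinite order.
\end{Claim}

Suppose that it has finite order $N$. Starting from a general point of $Y$
and applying $\sigma_a$ and $\sigma_b$ alternately, we return after $2lN$
non-zero steps. This gives an element of $F_\Omega$ with $2lN$ syllables
which is trivial in $N_s$. By Lemma~\ref{lem:linear}, $2LN>s$.

On the other hand, we can bound $N$ independently of $s$. Put $e=C_0s_0$,
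and let $E\subset\KK(Y)$ be the subfield generated over $\KK$ by the
functions $f\circ\psi^j$. Each of them has degree at most $e$ on
$\widetilde Y$, by Claim~\ref{cl:degree}. So $[\KK(Y):\KK(f)]\leq e$, and
$E$ is generated over $\KK(f)$ by at most $e$ of these functions. By the
primitive element theorem, $E=\KK(f,g)$ for a linear combination $g$ of
them, of degree at most $e^2$. Hence the smooth projective curve $Y_0$ with
function field $E$ has genus at most $e^3$.

Now $\psi$ induces an automorphism $\psi_0$ of $Y_0$ over $\KK$, of order
$N_0\geq N/e$, which fixes the image of $\nu_0$. If $Y_0$ has genus one,
then $N_0\leq6$. If its genus is larger, then $N_0\leq84e^3$ by Hurwitz's
theorem. If its genus is zero, then $Y_0\simeq\PP^1_{\KK}$ because it has
$\KK$-points, and $N_0\leq N_K$ because $\KK$ is an ultrapower of $K$. For
large $s$ this contradicts $2LN>s$, and the claim follows.

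\medskip
We can now finish the proof. A curve with an automorphism of infinite order
which fixes a point has genus zero. So $\widetilde Y\simeq\PP^1_{\KK}$, and
$\psi$ is the ultraproduct of elements $\psi_n\in\PGL_2(K)$. For almost all
$n$, the order of $\psi_n$ exceeds $N_K$, and is therefore infinite. Then
every point which is not fixed by $\psi_n$ has an infinite orbit.

Over $\Omega$, we choose a coordinate $z$ on $\widetilde Y$ with
$z(\nu_0)=\infty$, so that $\psi$ is an affine map. Choose a finite set
$\Sigma\ni\infty$ such that $\widetilde Y\setminus\Sigma$ maps
isomorphically onto an open subset $U$ of $Z$. Let $u$ be the function on
$\widetilde Y$ which equals $\mu$ on $U$ and vanishes on $\Sigma$. Its
support is infinite, because $S\cap Y$ is dense in $Y$. By
Claim~\ref{cl:involution}, we have $u\circ\psi=u$ outside a finite set, say
of $q$ points.

Since $\nu_0$ is a pole of $f$, it does not lie over a point of $Y$. So
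$\Omega[z]$ is contained in the normalization of $\Omega[Y]$. The
normalization of $\Omega[Z]$ is a finite module over $\Omega[Z]$, so its
conductor contains a non-zero-divisor. Thus there is a non-zero polynomial
$c(z)$, vanishing on $\Sigma\setminus\{\infty\}$, such that every
$g\in c\,\Omega[z]$, extended from $U$ to $Z$ by zero, belongs to
$\Omega[Z]$. By \eqref{eq:all},
\[
\sum_z u(z)g(z)=0\qquad\text{for all }g\in c\,\Omega[z].
\]
Put $j=2\deg c+1$. If $g$ is divisible by $c\cdot(c\circ\psi^{-j})$, then
this identity applies to both $g$ and $g\circ\psi^j$. Therefore
\[
\sum_z\bigl(u(z)-u(\psi^{-j}z)\bigr)g(z)=0 .
\]
The function $u-u\circ\psi^{-j}$ has finite support. By interpolation, this
support consists of zeros of $c\cdot(c\circ\psi^{-j})$. So it has at most
$2\deg c<j$ points.

Write $u$ as an ultraproduct of finitely supported functions $u_n$. For
almost all $n$, the support of $u_n$, without the fixed points of $\psi_n$,
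splits into maximal strings $z,\psi_nz,\psi_n^2z,\ldots$ of finite length.
Each string ends at a point where $u_n\circ\psi_n\neq u_n$, so there are at
most $q$ strings. As the support of $u$ is infinite, for almost all $n$
some string has at least $j$ points. It meets $j$ different orbits of
$\psi_n^j$. Each of these orbits has a first point in the support of $u_n$,
and at that point $u_n\neq u_n\circ\psi_n^{-j}$. Hence the support of
$u-u\circ\psi^{-j}$ has at least $j$ points. This contradiction proves the
theorem.
\end{proof}

\section{Superlinear growth of the number of syllables}

\begin{Theorem}
\label{thm:main}
If $K$ is cyclotomically finite, then $\delta_K(T)/T\to0$ as $T\to\infty$.
\end{Theorem}

\begin{proof}
Suppose not, and take $\kappa$, $s_1$ and a sequence of words as in
\S\ref{sec:extremal}. Put $\epsilon=\kappa/200$. Let $X_s\subset N_s(K)$ be
the image of the set of corners. Passing to a subsequence, we may assume
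that $\rho(s)=\lim|X_s|/T$ exists for every $s$. The function $\rho$ is
non-decreasing and at most $1$. So there is $s_0\geq s_1$ such that
$\rho(s)-\rho(s_0)<\epsilon/4$ for all $s\geq s_0$.

Fix $s\geq s_0$ for which Theorem~\ref{thm:cycles} holds. For large $T$,
Proposition~\ref{prop:cycle} gives a cycle $\mu$ with support
$S\subset X_s$ and
\[
\ord(\mu)\geq\epsilon T\geq\epsilon|S| .
\]
By Lemma~\ref{lem:support}, $|S|\geq\epsilon T/2$. Hence, for large $T$,
\[
|\pi_{s_0}(S)|\geq|S|-\bigl(|X_s|-|X_{s_0}|\bigr)\geq\epsilon T/4 .
\]
This is unbounded, which contradicts Theorem~\ref{thm:cycles}.
\end{proof}

\begin{Corollary}
\label{cor:fields}
If $K$ is finitely generated over $\QQ$, or is a finite extension of
$\QQ_p$, then $\delta_K(T)/T\to0$.
\end{Corollary}

\begin{proof}
In the first case, the algebraic numbers in $K$ form a number field, and
only finitely many roots of unity have degree at most $2$ over it. In the
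second case, $K$ has finitely many quadratic extensions, each containing
finitely many roots of unity.
\end{proof}

\begin{Corollary}
\label{cor:free}
For every $C>0$ there is $k_0$ such that, for $k\geq k_0$ and every free
group $F$, each non-trivial element of $\gamma_k(F)$ has at least $Ck$
syllables.
\end{Corollary}

\begin{proof}
The homomorphism $x_i\mapsto b^iab^{-i}$ is injective. It sends a
non-trivial element of $\gamma_k(F)$ with $T$ syllables to an element of
$F_\QQ$ of depth at least $k$ with at most $2T+1$ syllables. Thus
$k\leq\delta_\QQ(2T+1)$, and we apply Corollary~\ref{cor:fields}.
\end{proof}

\begin{Remark}
The proof gives no rate of convergence, because the level $s_0$ is chosen
by a limiting argument. In particular, it does not decide whether
$k^{1+c}$ syllables are needed for some $c>0$. It also uses polynomial
functions of all degrees, so it does not bound the order of vanishing of a
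word map on one fixed group such as $\operatorname{SU}(2)$.
\end{Remark}

\end{document}
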